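\documentclass[11pt, oneside, a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Reals}{\mathbb{R}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\Man}{\mathcal{M}}
\newcommand{\Om}{\boldsymbol{\Omega}}
\newcommand{\ex}{\mathbf{e}_x}
\newcommand{\ez}{\mathbf{e}_z}
\newcommand{\cv}{\mathbf{c}}
\newcommand{\mom}{\mathfrak{m}}
\newcommand{\Top}{\mathcal{T}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}

\title[Hidden symmetries and failure of rigidity]{Hidden symmetries and the failure of black hole rigidity for the Einstein-Vlasov system}
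\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hawking's rigidity theorem is shown to fail for smooth solutions of the Einstein-Vlasov system: there are stationary, asymptotically flat black holes, arbitrarily close to Schwarzschild, whose horizon has non-zero angular velocity and whose only Killing field is the stationary one. There are also smooth, time-periodic black holes with no Killing field at all. The proof uses a hidden symmetry of Lense-Thirring metrics, acting on Vlasov fields by multiplication, to build rotating shells of matter whose gravitational field is exactly Schwarzschild on both sides.
\end{abstract}

\maketitle

\section{Introduction}

We show that a smooth, stationary, rotating black hole surrounded by collisionless matter need not be axisymmetric.

Given $M>0$, let $\Man=\Reals\times(2M,\infty)\times S^2$, with points written as $(t,r,n)$ and $n$ a unit vector in $\Reals^3$. All the metrics considered here have the form
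\begin{align}
g=-N^2\di t^2+B^2\di r^2+r^2\left|\di n-\Om\times n\,\di t\right|^2 ,
\label{eq:Metric}
\end{align}
where $N$ and $B$ are positive functions of $r$, and $\Om=\Om(t,r)\in\Reals^3$ is the angular velocity with which inertial frames are dragged. The Schwarzschild metric of mass $M$ is the case $N^2=B^{-2}=1-2M/r$, $\Om=0$.

A collisionless gas of particles of unit mass is described by a non-negative function $f$ on the bundle $\mathcal{P}$ of future-directed unit timelike vectors. With $\mathcal{X}$ the generator of the geodesic flow and $G$ the Einstein tensor, the Einstein-Vlasov system is
\begin{align}
\mathcal{X}f&=0, &
G^{ab}&=8\pi T^{ab}, &
T^{ab}&=\int_{\mathcal{P}_x} f\,v^av^b\,\frac{\di v^1\di v^2\di v^3}{v^0},
\label{eq:EV}
\end{align}
where components refer to an orthonormal frame. Since $f\geq0$, the dominant and strong energy conditions hold. See \cite{LivingReview} for background.

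We prove the following two theorems.

\begin{theorem}[A rotating black hole without axisymmetry]
\label{thm:Stationary}
For every $M>0$ there is a smooth solution $(g,f)$ of the system \eqref{eq:EV} on $\Man$, with $f\geq0$ and $g$ of the form \eqref{eq:Metric}, that has the following properties.
\begin{enumerate}
\item\label{it:Flat} On the support of $f$, the momenta are bounded and $r$ lies in a compact subset of $(6M,\infty)$. For large $r$, $g$ is a Schwarzschild metric in its standard coordinates.
\item\label{it:Horizon} The metric extends smoothly across $r=2M$, where it has a connected, non-degenerate, bifurcate horizon. The domain of outer communications is $\Man$, and it is globally hyperbolic.
\item\label{it:Rotating} The vector field $\partial_t$ is Killing and preserves $f$. The horizon rotates: $\partial_t$ is tangent to it and is spacelike on it away from the two poles.
\item\label{it:Killing} Every Killing field of $(\Man,g)$ is a constant multiple of $\partial_t$.
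\end{enumerate}
The metric can be taken arbitrarily close to the Schwarzschild metric of mass $M$, in the $C^k$ norm for any given $k$, on any given compact range of $r$.
\end{theorem}

\begin{theorem}[A time-periodic black hole without Killing fields]
\label{thm:Periodic}
Theorem \ref{thm:Stationary} remains true if properties \eqref{it:Rotating} and \eqref{it:Killing} are replaced by the following: for some $P>0$ the map $t\mapsto t+P$ preserves $g$ and $f$, and $(\Man,g)$ has no non-zero Killing field.
\end{theorem}

The word ``rotating'' is used as in the rigidity theorem. It means that the stationary Killing field is not tangent to the generators of the horizon, so that the horizon has non-zero angular velocity and is surrounded by an ergoregion. In our examples this rotation is entirely due to frame dragging by the matter. A neighbourhood of the horizon is isometric to part of a Schwarzschild spacetime, and the Komar angular momentum of the horizon is zero. We do not obtain examples in which it is non-zero. Each point of $\Man$ has a neighbourhood which is stationary and axisymmetric, and what fails is the global extension of these symmetries. Nothing is claimed about the vacuum equations or about stability.

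The idea on which the proof rests is taken from the work of Andersson, Blue, and Joudioux \cite{ABJ}. They observe that a hidden symmetry, that is, a constant of motion coming from a Killing tensor, acts on Vlasov fields by multiplication, and that each product has its own conserved stress-energy tensor. This lets them tailor a radial estimate on the Kerr spacetime to the constants of motion of each particle. We use the same freedom to solve an inverse problem: the metric is written down first, and the function of the constants of motion is then chosen so that the stress-energy tensor is the Einstein tensor. When $\Om$ is independent of $t$ and has a fixed direction, \eqref{eq:Metric} is a generalised Lense-Thirring metric, and these are known to have an exact Killing tensor \cite{BBSV,GrayKubiznak,GHKMS}. The Killing tensor allows us to prescribe the matter separately for each orbital inclination, and it keeps the polar orbits out of the black hole. The result is a shell that turns the region inside it rigidly and has no other non-spherical effect on either side. Such shells can be nested with different axes.

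Hawking \cite{Hawking,HawkingEllis} argued that a stationary, analytic black hole with a rotating horizon is axisymmetric, in vacuum or in the presence of well-behaved matter; see \cite{Chrusciel,ChruscielCosta} for precise versions. Whether analyticity can be removed is a long-standing question, surveyed in \cite{IKReview}. For smooth metrics, the second Killing field was constructed inside the horizon in \cite{FRW} and, in vacuum, on both sides of the bifurcation sphere in \cite{AIKLocal}. Global rigidity holds in vacuum near the Kerr family \cite{AIKKerr} and when the stationary field is small on the bifurcation sphere \cite{AIKSmall}. The smooth vacuum problem is also the subject of the recent preprints \cite{Radu1,Radu2,HLLZ}. In the negative direction, \cite{IKLocal} gives a counterexample that is local, being defined near one point of the horizon. Theorem \ref{thm:Stationary} is a global counterexample with a standard matter model. It shows in particular that the conclusions of \cite{AIKKerr,AIKSmall} do not survive the addition of an arbitrarily small amount of Vlasov matter.

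Earlier solutions with little symmetry lie outside the scope of the rigidity theorem. The elastic bodies of \cite{ABS} have no horizon, the magnetically charged black holes of \cite{RidgwayWeinberg} are static, and the black holes of \cite{DHS} are asymptotically anti-de Sitter. For the Einstein-Vlasov system, static spherical shells around a black hole were constructed in \cite{Rein,JabiriStatic}, axisymmetric solutions without a horizon in \cite{AKRStatic,AKRRotating}, and axisymmetric solutions near Kerr in \cite{JabiriKerr}; see the review \cite{AmesAndreasson}.

Theorem \ref{thm:Periodic} should be compared with the fact that time-periodic vacuum spacetimes are stationary near infinity \cite{AlexakisSchlue}. Our solutions are static near infinity, but not stationary. They also show that, outside spherical symmetry, smooth small perturbations of a Schwarzschild black hole by Vlasov matter need not settle down. In spherical symmetry, phase mixing over long times is proved in \cite{Eo}.

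Several other ingredients have a history. Frame dragging inside a rotating shell is studied in \cite{BrillCohen}, and \cite{Will} finds perturbatively that surrounding matter can give angular velocity to a black hole without angular momentum. Realising a given density by superposing orbits, and the use of Abel's integral equation for this purpose, are classical in stellar dynamics \cite{Eddington,Schwarzschild}. The use of localised pieces that can be oriented independently has a parallel in the steady Euler flows of \cite{Gavrilov}.

Section \ref{sec:Prel} computes the Einstein tensor of a Lense-Thirring metric and the stress-energy tensor of a Vlasov field on it. Section \ref{sec:Construction} contains the construction. Static shells are built in Section \ref{sec:Static}, superpositions of orbits are introduced in Section \ref{sec:Orbits}, the resulting integral equation is solved in Section \ref{sec:Weights}, and the theorems are proved in Section \ref{sec:Closing}.

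\section{Preliminaries}
\label{sec:Prel}

A prime denotes a derivative in $r$. Tensor components refer to the frame \eqref{eq:Frame} unless they carry coordinate labels. The letter $J$ always stands for a compact subinterval of $(2M,\infty)$.

\subsection{The Lense-Thirring geometry}
\label{sec:Geometry}

Let $R(t)$ be the rotation through the angle $t|\cv|$ about a fixed vector $\cv$. The substitution $n=R(t)\tilde n$ preserves the form \eqref{eq:Metric} and replaces $\Om$ by
\begin{align}
\tilde{\Om}=R(t)^{-1}(\Om-\cv).
\label{eq:RotatingFrame}
\end{align}
Thus, on a range of $r$ where $\Om$ is constant, $g$ is isometric to the static metric $g_0$ which has the same $N$ and $B$ and has $\Om=0$.

For the rest of Section \ref{sec:Prel}, let $\Om=\varpi(r)\ez$. In polar coordinates about $\ez$,
\begin{align}
g=-N^2\di t^2+B^2\di r^2+r^2\left(\di\theta^2+\sin^2\theta\,(\di\phi-\varpi\,\di t)^2\right),
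\label{eq:LT}
\end{align}
and an orthonormal frame is
\begin{align}
e_0&=\frac{\partial_t+\varpi\partial_\phi}{N}, &
e_1&=\frac{\partial_r}{B}, &
e_2&=\frac{\partial_\theta}{r}, &
e_3&=\frac{\partial_\phi}{r\sin\theta}.
\label{eq:Frame}
\end{align}
The Einstein tensor $G_0$ of $g_0$ is diagonal in the corresponding frame. Writing $B^{-2}=1-2m/r$, one has
\begin{align}
G_0^{00}&=\frac{2m'}{r^2}, &
G_0^{11}&=\frac{2(r-2m)N'}{r^2N}-\frac{2m}{r^3}, &
G_0^{22}&=G_0^{33},
\label{eq:StaticEinstein}
\end{align}
and the Bianchi identity reads
\begin{align}
(r^2NG_0^{11})'+r^2N'G_0^{00}-2rNG_0^{22}=0 .
\label{eq:Bianchi}
\end{align}

\begin{lemma}
\label{lem:Einstein}
Let $k=r\varpi'/(2NB)$. Up to symmetry, the non-zero components of the Einstein tensor of the metric \eqref{eq:LT} are
\begin{gather*}
G^{00}=G_0^{00}-k^2\sin^2\theta,\qquad
G^{11}=G_0^{11}+k^2\sin^2\theta,\qquad
G^{03}=-\frac{(r^3k)'}{Br^3}\sin\theta,\\
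G^{22}=G_0^{22}-k^2\sin^2\theta,\qquad
G^{33}=G_0^{22}-3k^2\sin^2\theta .
\end{gather*}
\end{lemma}

\begin{proof}
The metric $h$ induced on the surfaces of constant $t$ and the lapse $N$ do not depend on $\varpi$. The shift is $\beta=-\varpi\partial_\phi$. The second fundamental form $K=(2N)^{-1}\Lie_\beta h$ has $K_{13}=K_{31}=-k\sin\theta$ as its only non-zero components, so it is trace-free. With $D$ the connection of $h$, the Gauss, Codazzi, and evolution equations are therefore
\begin{gather*}
2G^{00}=\mathrm{Scal}(h)-|K|^2,\qquad G^{0i}=D_jK^{ji},\\
\Ric(g)_{ij}=\Ric(h)_{ij}-N^{-1}D_iD_jN-2K_{il}K^l{}_j+N^{-1}(\Lie_\beta K)_{ij}.
\end{gather*}
The first gives $G^{00}$. Since $K$ is axisymmetric and odd under $\phi\mapsto-\phi$, the second gives $G^{01}=G^{02}=0$. Since $\partial_\phi$ is Killing for $h$, it also gives
\begin{align*}
r\sin\theta\,G^{03}=\frac{1}{Br^2}\partial_r\left(Br^2K^r{}_\phi\right)=-\frac{(r^3k)'}{Br^2}\sin^2\theta .
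\end{align*}
In the third equation,
\begin{align*}
K_{il}K^l{}_j&=k^2\sin^2\theta\,\diag(1,0,1), &
N^{-1}\Lie_\beta K&=4k^2\sin^2\theta\,\diag(1,0,0).
\end{align*}
Hence the spatial Ricci components of $g$ exceed those of $g_0$ by $2k^2\sin^2\theta\,\diag(1,0,-1)$, which is trace-free. The scalar curvature of $g$ equals $2\sum_i\Ric(g)_{ii}-2G^{00}$, so it exceeds that of $g_0$ by $2k^2\sin^2\theta$. The spatial components of $G$ follow.
\end{proof}

\subsection{The stress-energy tensor and the hidden symmetry}
\label{sec:StressEnergy}

For the metric \eqref{eq:LT},
\begin{align*}
g^{-1}(v,v)&=-\frac{(v_t+\varpi v_\phi)^2}{N^2}+\frac{v_r^2}{B^2}+\frac{L^2}{r^2}, &
L^2&=v_\theta^2+\frac{v_\phi^2}{\sin^2\theta}.
\end{align*}
This Poisson commutes with the energy $E=-v_t$, with $v_\phi$, and with $L^2$. Where $\varpi'\neq0$ the metric is not spherically symmetric, and the conservation of $L^2$ is the hidden symmetry. Where $L>0$, the cosine of the orbital inclination, $\mu=v_\phi/L\in[-1,1]$, is also conserved.

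Parametrise the fibres of $\mathcal{P}$ by
\begin{align*}
v&=\gamma e_0+ue_1+w(\sin\alpha\,e_2+\cos\alpha\,e_3), &
\gamma&=\sqrt{1+u^2+w^2},
\end{align*}
with $w\geq0$. Then
\begin{align}
L&=rw, & \mu&=\sin\theta\cos\alpha, & E&=N\gamma+\varpi\mu L .
\label{eq:Constants}
\end{align}
Particles with a given $\mu$ thus see the frame dragging $\mu\varpi$. It is convenient to treat the values $\pm\mu$ together by allowing $w$, and $\ell=rw$, to take either sign.

\begin{definition}
Let $F(E,\ell)$ be smooth, with compact support in $\{\ell\neq0\}$. Its radial moments $\mom[F;\varpi]=(\rho,j,q,p)$ are the functions of $r\in J$ given by
\begin{align}
(\rho,j,q,p)=\int_{\Reals^2}F(N\gamma+\varpi rw,\,rw)\,(\gamma^2,\gamma w,w^2,u^2)\,\frac{|w|\,\di u\,\di w}{\gamma}.
\label{eq:Moments}
\end{align}
\end{definition}

\begin{lemma}
\label{lem:StressEnergy}
Let $\varpi=\varepsilon\omega$ with $\omega\in C^\infty(J)$. Let $F^s(E,\ell)$, $|s|\leq\varepsilon$, be smooth in all three variables, with support in a fixed compact subset of $\{\ell\neq0\}$. Then
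\begin{align}
f=F^{\varepsilon\mu}(E,L)+F^{-\varepsilon\mu}(E,-L)
\label{eq:Ansatz}
\end{align}
is a smooth solution of $\mathcal{X}f=0$ over $\Reals\times J\times S^2$, invariant under $\partial_t$ and $\partial_\phi$. If $(\rho^s,j^s,q^s,p^s)=\mom[F^s;s\omega]$, the non-zero components of its stress-energy tensor are
\begin{align*}
(T^{00},T^{03},T^{11},T^{22},T^{33})
=\int_0^{2\pi}\left(\rho^s,\ j^s\cos\alpha,\ p^s,\ q^s\sin^2\alpha,\ q^s\cos^2\alpha\right)\Big|_{s=\varepsilon\sin\theta\cos\alpha}\di\alpha .
\end{align*}
\end{lemma}

\begin{proof}
The function $f$ depends only on constants of motion, and it vanishes near $L=0$, the only place where $L$ and $\mu$ are not smooth. The measure in \eqref{eq:EV} is $\gamma^{-1}w\,\di u\,\di w\,\di\alpha$. In the contribution of the second term of \eqref{eq:Ansatz}, substitute $(w,\alpha)\mapsto(-w,\alpha+\pi)$, which does not change $v$. By \eqref{eq:Constants}, the two terms then combine to
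\begin{align*}
T^{ab}=\int_0^{2\pi}\!\int_{\Reals^2}F^s(N\gamma+s\omega rw,\,rw)\,v^av^b\,\frac{|w|\,\di u\,\di w}{\gamma}\,\di\alpha,
\qquad s=\varepsilon\sin\theta\cos\alpha .
\end{align*}
The components that are not listed are odd in $u$ or in $\alpha$.
\end{proof}

Since $f$ can be multiplied by any function of $\mu$, the radial component of $\nabla_aT^{ab}=0$ holds for each inclination separately. This is the content of the next lemma.

\begin{lemma}
\label{lem:Radial}
The moments $\mom[F;\varpi]$ satisfy
\begin{align}
(r^2Np)'+r^2N'\rho+r^3\varpi'j-rNq=0 .
\label{eq:Radial}
\end{align}
\end{lemma}

\begin{proof}
Let $H(r,u,\ell)=N\sqrt{1+u^2+\ell^2/r^2}+\varpi\ell$, and evaluate $F$ at $(H,\ell)$. Then $\partial_r(F\partial_uH)=\partial_u(F\partial_rH)$. Multiply by $u|\ell|$, integrate in $u$ and $\ell$, and use
\begin{align*}
|\ell|\,\di\ell&=r^2|w|\,\di w, &
u\partial_uH&=\frac{Nu^2}{\gamma}, &
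\partial_rH&=N'\gamma+r\varpi'w-\frac{Nw^2}{r\gamma}. \qedhere
\end{align*}
\end{proof}

\section{The construction of rotating shells}
\label{sec:Construction}

Given $N$, $B$, and $\omega\in C^\infty(J)$, put $k_s=sr\omega'/(2NB)$ and define, in the order $(\rho,j,q,p)$,
\begin{align}
\Theta^s=\frac{1}{16\pi^2}\left(G_0^{00},\,0,\,2G_0^{22},\,G_0^{11}\right)
+\frac{1}{8\pi^2}\left(-k_s^2,\,-\frac{(r^3k_s)'}{Br^3},\,-4k_s^2,\,k_s^2\right).
\label{eq:Target}
\end{align}
The heart of the proof is to find a family $F^s$ as in Lemma \ref{lem:StressEnergy} such that, for all small $s$,
\begin{subequations}
\label{eq:Core}
\begin{align}
F^s&\geq0, \label{eq:CorePositive}\\
F^s(N\gamma+s\omega\ell,\ell)&=0\quad\text{for $r$ in a fixed neighbourhood of $\partial J$}, \label{eq:CoreConfined}\\
\mom[F^s;s\omega]&=\Theta^s . \label{eq:CoreMoments}
\end{align}
\end{subequations}
The second property allows $f$ to be extended by zero outside $J$. The third gives the Einstein equations, as we now check.

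\begin{lemma}
\label{lem:Target}
The functions $\Theta^s$ satisfy \eqref{eq:Radial} with $\varpi=s\omega$. If \eqref{eq:CoreMoments} holds for $|s|\leq\varepsilon$, then the metric \eqref{eq:LT} with $\varpi=\varepsilon\omega$ and the function \eqref{eq:Ansatz} solve \eqref{eq:EV} over $\Reals\times J\times S^2$.
\end{lemma}

\begin{proof}
The first term of \eqref{eq:Target} satisfies \eqref{eq:Radial} by \eqref{eq:Bianchi}. For the second, divide \eqref{eq:Radial} by $r^2N$ and use $rs\omega'/N=2Bk_s$. The left side becomes
\begin{align*}
p'+\frac{N'}{N}(\rho+p)+\frac{2p-q}{r}+2Bk_sj
=\frac{1}{8\pi^2}\left(2k_sk_s'+\frac{6k_s^2}{r}-\frac{2k_s(r^3k_s)'}{r^3}\right)=0 .
\end{align*}
For $s=\varepsilon\sin\theta\cos\alpha$ one has $k_s=k_\varepsilon\sin\theta\cos\alpha$. The integrals over $[0,2\pi]$ of $\cos^2\alpha$, $\cos^2\alpha\sin^2\alpha$, and $\cos^4\alpha$ are $\pi$, $\pi/4$, and $3\pi/4$. Inserting these in Lemma \ref{lem:StressEnergy}, one finds that $8\pi T$ is the tensor in Lemma \ref{lem:Einstein}.
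\end{proof}

We will take $F^s=F_0^s+F_1^s$. The first term comes from a static shell. It is positive near a band of circular orbits, and it satisfies \eqref{eq:CoreMoments} up to an error of size $O(s)$. The second term has no sign and removes this error exactly. It is supported where the first is positive, so that \eqref{eq:CorePositive} holds for small $s$.

\subsection{The static shells}
\label{sec:Static}

This subsection provides the functions $N$ and $B$ and the first term $F_0^s$. Let
\begin{align*}
V(r,\ell)=N\sqrt{1+\ell^2/r^2}
\end{align*}
be the effective potential of $g_0$.

\begin{definition}
\label{def:Shell}
The interval $J$ carries a static shell of $g_0$ if there are an interval $I=[x_-,x_+]$ in the interior of $J$, numbers $0<\ell_1<\ell_2$ and $0<\lambda_-<\lambda_+$, and a smooth function $F_0(E,\ell)\geq0$, even in $\ell$ and compactly supported in $\{\ell\neq0\}$, such that the following hold.
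\begin{enumerate}
\item[(S1)] On $J\times[\ell_1,\ell_2]$, $\partial_r^2V>0$ and $\partial_r\partial_\ell V<0$. On $J$, $\partial_rV(r,\ell_1)>0>\partial_rV(r,\ell_2)$.
\item[(S2)] If $r\in J$, $(E,\ell)\in\supp F_0$, and $V(r,\ell)\leq E$, then $r\notin\partial J$. Moreover, $|\ell|<\lambda_-$ if $r\leq x_-$, and $|\ell|>\lambda_+$ if $r\geq x_+$.
\item[(S3)] If $r\in I$, $\ell\in[\ell_1,\ell_2]$, and $\partial_rV(r,\ell)=0$, then $F_0(V(r,\ell),\ell)>0$.
\item[(S4)] $\mom[F_0;0]=\Theta^0$ on $J$.
\end{enumerate}
\end{definition}

The points of $J\times\supp F_0$ at which the conclusion of (S2) fails form a compact set, on which $V>E$. Hence (S2) persists under uniformly small changes of $V$. Conditions (S1) and (S3) persist under changes of $N$ that are small in $C^2$.

\begin{lemma}
\label{lem:Static}
There are disjoint intervals $J_1,J_2,J_3\subset(6M,\infty)$, listed from the outermost inwards, and, for each small $\delta>0$, a smooth static metric $g_0$ on $\Man$ with the following properties. Each $J_i$ carries a static shell, and $G_0=0$ outside these intervals. Beyond $J_1$, $g_0$ is a Schwarzschild metric of positive mass in standard coordinates. Inside $J_3$, $B^{-2}=1-2M/r=c_\infty^2N^2$ for a constant $c_\infty>0$. As $\delta\to0$, $N$ and $B$ converge to their Schwarzschild values, smoothly on compact sets.
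\end{lemma}

\begin{proof}
Begin with $N^2=1-2M/r$. Then
\begin{align*}
\partial_r(V^2)=2r^{-4}\left(Mr^2-\ell^2(r-3M)\right),
\end{align*}
which vanishes at $\ell=\ell_c(r)=r\sqrt{M/(r-3M)}$. At such a point with $r>6M$,
\begin{align*}
\partial_r^2(V^2)&=\frac{2M(r-6M)}{r^3(r-3M)}>0, &
\partial_r\partial_\ell(V^2)&<0 .
\end{align*}
Given $r_0>6M$, choose $\ell_1<\ell_c(r_0)<\ell_2$ close together, and then a short interval $J$ about $r_0$. Then (S1) holds, and $\ell_c$ is increasing on $J$. Let $r_c$ be its inverse, and let $E_c(\ell)=V(r_c(\ell),\ell)$.

Choose any $I$ in the interior of $J$, and $\ell_c(x_-)<\lambda_-<\lambda_+<\ell_c(x_+)$. Let
\begin{align*}
F_0(E,\ell)=\delta\,\vartheta_1(|\ell|)\,\vartheta_2\big(E-E_c(|\ell|)\big),
\end{align*}
where $\vartheta_1,\vartheta_2\geq0$ are smooth, $\vartheta_1$ is positive on $\ell_c(I)$ and supported in the interior of $\ell_c(J)$, and $\vartheta_2$ is positive at $0$ and supported in $[-\eta,\eta]$. Then (S3) holds. If $(E,\ell)\in\supp F_0$ and $V(r,\ell)\leq E$, convexity gives $|r-r_c(|\ell|)|\leq C\sqrt\eta$. So (S2) holds if $\eta$ is small. Make these choices, independently of $\delta$, for three disjoint intervals.

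Now solve
\begin{align*}
m'&=8\pi^2r^2\rho, &
\frac{N'}{N}&=\frac{m+8\pi^2r^3p}{r(r-2m)}
\end{align*}
outwards, starting from $m=M$ and $N^2=1-2M/r$ inside $J_3$. Here $\rho$ and $p$ are given by \eqref{eq:Moments}, with $F=F_0$ and $\varpi=0$, on each $J_i$, and they are zero elsewhere. By (S2), they are smooth functions of $(r,N)$ for $N$ near its Schwarzschild value. They are proportional to $\delta$. For small $\delta$, the solution therefore exists past $J_1$, and it converges smoothly to the Schwarzschild solution as $\delta\to0$. Thus (S1)--(S3) persist. Beyond $J_1$, $m$ is constant and $N=c_\infty\sqrt{1-2m/r}$, with $c_\infty\to1$ as $\delta\to0$.

By \eqref{eq:StaticEinstein}, $G_0^{00}=16\pi^2\rho$ and $G_0^{11}=16\pi^2p$. Since $F_0$ is even in $\ell$, $j=0$. Comparing \eqref{eq:Bianchi} with \eqref{eq:Radial} gives $G_0^{22}=8\pi^2q$. This is (S4), and it also shows that $G_0=0$ outside the $J_i$. Finally, replace $N$ by $N/c_\infty$ and $F_0(E,\ell)$ by $F_0(c_\infty E,\ell)$, which preserves (S1)--(S4).
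\end{proof}

From now until the end of Lemma \ref{lem:Shell}, we fix a static shell and a function $\omega\in C^\infty(J)$ with $\supp\omega'\subset I$. The parameter $s$ ranges over an interval about $0$, which will be shrunk finitely many times.

Let $\bar\omega(\ell)$ be a smooth function equal to $\omega(x_-)$ for $|\ell|\leq\lambda_-$ and to $\omega(x_+)$ for $|\ell|\geq\lambda_+$. Define
\begin{align*}
F_0^s(E,\ell)=F_0\big(E-s\bar\omega(\ell)\ell,\,\ell\big).
\end{align*}

\begin{lemma}
\label{lem:Error}
The family $F_0^s$ satisfies \eqref{eq:CoreConfined}. The error $\mathcal{E}^s=\Theta^s-\mom[F_0^s;s\omega]$ is smooth in $(s,r)$, is supported in $I$, vanishes for $s=0$, and satisfies \eqref{eq:Radial} with $\varpi=s\omega$.
\end{lemma}

\begin{proof}
One has
\begin{align}
F_0^s(N\gamma+s\omega\ell,\ell)=F_0\big(N\gamma+s(\omega(r)-\bar\omega(\ell))\ell,\,\ell\big),
\label{eq:Shifted}
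\end{align}
and $N\gamma\geq V(r,\ell)$. Since (S2) persists under small changes of $V$, its conclusions hold on the support of \eqref{eq:Shifted}. This gives \eqref{eq:CoreConfined}. It also shows that, for $r\notin I$, $\omega(r)=\bar\omega(\ell)$ wherever either \eqref{eq:Shifted} or $F_0(N\gamma,\ell)$ is non-zero. These two functions therefore agree for $r\notin I$. As $k_s=0$ there, (S4) gives $\mathcal{E}^s=0$ outside $I$. The remaining claims follow from (S4) and Lemmas \ref{lem:Radial} and \ref{lem:Target}.
\end{proof}

\subsection{Set-up for superpositions of orbits}
\label{sec:Orbits}

Here we label orbits by their turning points, which makes the moments integral operators of Abel type. Let $V_s(r,\ell)=V(r,\ell)+s\omega(r)\ell$. For small $s$, this also satisfies (S1).

For $a,b\in J$, the divided difference
\begin{align*}
V_s[a,b](\ell)=\int_0^1\partial_rV_s(a+\sigma(b-a),\ell)\,\di\sigma
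\end{align*}
has negative derivative in $\ell$ and changes sign on $[\ell_1,\ell_2]$. So it has a unique zero $\ell_+(a,b;s)$ there, which is smooth in all variables. Since $\partial_r^2V_s>0$, $\ell_+$ is strictly increasing in $a$ and in $b$. As $V_s(r,-\ell)=V_{-s}(r,\ell)$, there is also the negative zero $\ell_-(a,b;s)=-\ell_+(a,b;-s)$. Put
\begin{align*}
E_\pm(a,b;s)=V_s(a,\ell_\pm)=V_s(b,\ell_\pm).
\end{align*}
If $a<b$, strict convexity gives
\begin{align}
\{r\in J: V_s(r,\ell_\pm)\leq E_\pm\}=[a,b],
\label{eq:Range}
\end{align}
and $a$ and $b$ are simple roots of $V_s(\cdot,\ell_\pm)=E_\pm$. By the implicit function theorem, each map $(a,b)\mapsto(E_\pm,\ell_\pm)$, restricted to $a<b$ in the interior of $J$, is a diffeomorphism onto an open set. It depends smoothly on $s$.

Along the orbit with constants $(E_\pm,\ell_\pm)$,
\begin{align}
w&=\frac{\ell_\pm}{r}, &
\gamma&=\frac{E_\pm-s\omega(r)\ell_\pm}{N(r)}, &
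u^2&=\frac{E_\pm-V_s(r,\ell_\pm)}{N(r)}\left(\gamma+\sqrt{1+w^2}\right).
\label{eq:AlongOrbit}
\end{align}
We use these formulas for all $(r,a,b)\in J^3$; note that $\gamma>0$ for small $s$. Now $E_\pm-V_s(r,\ell_\pm)$ is $(r-a)(b-r)$ times the second divided difference of $V_s$ at $a,b,r$, which is smooth and positive. Hence
\begin{align*}
u^2=(r-a)(b-r)\,c_\pm(r,a,b;s)^2
\end{align*}
with $c_\pm$ smooth and positive. Define the smooth $\Reals^3$-valued functions
\begin{align*}
\kappa_\pm(r,a,b;s)=\frac{(\gamma^2,\gamma w,w^2)}{r^2Nc_\pm}.
\end{align*}

By (S3) and continuity, we can fix $d>0$ such that
\begin{align}
F_0(E_\pm,\ell_\pm)>0\quad\text{for $s=0$, $a,b\in I$, and $0\leq b-a\leq d$.}
\label{eq:Room}
\end{align}
Let $\Orb=\{(a,b)\in I\times I: 0<b-a<d\}$.

\begin{definition}
A weight is a pair $\Psi=(\Psi_+,\Psi_-)$ of smooth real functions on $\Reals^2$ whose supports are compact subsets of $\Orb$. The associated function $F[\Psi;s]$ is defined by
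\begin{align*}
2|\ell_\pm|\left|\frac{\partial(E_\pm,\ell_\pm)}{\partial(a,b)}\right|F[\Psi;s](E_\pm,\ell_\pm)=\Psi_\pm(a,b)
\end{align*}
on the images of the two diffeomorphisms, and it is zero elsewhere.
\end{definition}

The function $F[\Psi;s]$ is smooth in $(s,E,\ell)$ and linear in $\Psi$. By \eqref{eq:Range}, it only populates orbits that stay in $I$.

\begin{lemma}
\label{lem:Abel}
The moments $(\rho,j,q,p)=\mom[F[\Psi;s];s\omega]$ are supported in $I$ and are given by
\begin{align}
(\rho,j,q)=\Top_s\Psi&:=\sum_\pm\iint_{a<r<b}\frac{\Psi_\pm\,\kappa_\pm}{\sqrt{(r-a)(b-r)}}\,\di a\,\di b,
\label{eq:AbelThree}\\
r^2Np&=\sum_\pm\iint_{a<r<b}\Psi_\pm\,c_\pm\sqrt{(r-a)(b-r)}\,\di a\,\di b .
\label{eq:AbelPressure}
\end{align}
\end{lemma}

\begin{proof}
At fixed $r$, the map $(u,w)\mapsto(E,\ell)$ is two-to-one, and its Jacobian has modulus $Nr|u|/\gamma$. So the measure in \eqref{eq:Moments} becomes $2|\ell|\,\di E\,\di\ell/(r^2N|u|)$ on the set $V_s(r,\ell)<E$. Change variables to $(a,b)$ and use \eqref{eq:Range}.
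\end{proof}

\subsection{Choosing the weights on orbits}
\label{sec:Weights}

We now solve $\Top_s\Psi=Y$ for a given triple $Y=(\rho,j,q)$. There are three steps. Orbits with one turning point confined to a small interval give an inverse up to a compact operator. Nearly circular orbits show that the range is dense, apart from the one constraint imposed by \eqref{eq:Radial}. A Neumann series then gives an exact solution.

Let $H^m_I$ and $C^\infty_I$ denote the functions in $H^m(\Reals;\Reals^3)$ and $C^\infty(\Reals;\Reals^3)$ that are supported in $I$. We use one standard fact: a kernel $k(r,b)(b-r)_+^{\nu}$, with $k$ smooth and $\nu>-1$, defines a pseudodifferential operator of order $-\nu-1$. After localisation it maps $H^m$ to $H^{m+\nu+1}$ for all real $m$, with norm controlled by finitely many derivatives of $k$ \cite[\S\S18.1--18.2]{Hormander}. In particular, for smooth $\varphi$ vanishing for large $r$, put
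\begin{align*}
D^{-1/2}\varphi(r)&=\frac{1}{\sqrt\pi}\int_r^\infty\frac{\varphi(b)}{\sqrt{b-r}}\,\di b, &
D^{1/2}&=-\partial_rD^{-1/2}.
\end{align*}
These operators have orders $-1/2$ and $1/2$, and $D^{-1/2}D^{1/2}\varphi=\varphi$. Both preserve the property of vanishing on a given half-line $[x,\infty)$.

\begin{lemma}[Approximate inverse]
\label{lem:Parametrix}
There are linear maps $Q_s$ from $C^\infty_I$ to weights, and operators $S_s$, such that $\Top_sQ_s=1-S_s$ on $C_I^\infty$. For each integer $m\geq0$, $S_s$ is a smooth function of $s$ with values in the bounded operators from $H^m_I$ to $H^{m+1}_I$. If $Y^s\in C^\infty_I$ is smooth in $(s,r)$, then $Q_sY^s$ is smooth in $(s,a,b)$, and it is supported in a fixed compact subset of $\Orb$.
\end{lemma}

\begin{proof}
Let $x\in I$ with $x>x_-$. Choose disjoint compact intervals $A_1$ and $A_2$ in $I$, and an open interval $U\ni x$ with closure in the interior of $J$. Arrange that $A_1$, $A_2$, and $\overline U$ are disjoint, lie in this order from left to right, and have a union of diameter less than $d$. Let $\chi_i\geq0$ be smooth, not identically zero, and supported in $A_i$. Given $\varphi=(\varphi_1,\varphi_2,\varphi_3)\in C_c^\infty(U;\Reals^3)$ which vanishes on $[x_+,\infty)$, define a weight by
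\begin{align}
\Psi_-&=\chi_1(a)\varphi_1(b), &
\Psi_+&=\chi_1(a)\varphi_2(b)+\chi_2(a)\varphi_3(b).
\label{eq:LocalWeight}
\end{align}
By \eqref{eq:AbelThree},
\begin{align*}
\Top_s\Psi(r)=\int_r^\infty\frac{\mathcal{K}_s(r,b)\varphi(b)}{\sqrt{b-r}}\,\di b ,
\end{align*}
where the columns of the $3\times3$ matrix $\mathcal{K}_s$ are
\begin{align*}
\int_{a<r}\frac{\chi(a)\,\kappa(r,a,b;s)}{\sqrt{r-a}}\,\di a,
\qquad(\chi,\kappa)=(\chi_1,\kappa_-),\ (\chi_1,\kappa_+),\ (\chi_2,\kappa_+).
\end{align*}
The substitution $a=r-y^2$ shows that $\mathcal{K}_s(r,b)$ is smooth in $(s,r,b)$.

We claim that $\mathcal{K}_s(b,b)$ is invertible for $b\in U$. At $r=b$ one has $\gamma=\sqrt{1+w^2}$, so $\kappa_\pm$ is a positive multiple of $(1,\nu,\nu^2)$, where $\nu=\ell_\pm/\sqrt{b^2+\ell_\pm^2}$. Since $\ell_-<0<\ell_+$, and $\ell_+$ is strictly increasing in $a$, the values of $\nu$ occurring in the three columns lie in three disjoint intervals, in increasing order. By multilinearity, $\det\mathcal{K}_s(b,b)$ is the integral of a positive Vandermonde determinant against a non-zero positive measure. This proves the claim.

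Let $\zeta,\tilde\zeta\in C_c^\infty(U)$, with $\tilde\zeta=1$ near $\supp\zeta$. For $Y\in C^\infty_I$, take
\begin{align*}
\varphi(b)=\pi^{-1/2}\,\mathcal{K}_s(b,b)^{-1}\,\tilde\zeta(b)\,D^{1/2}(\zeta Y)(b).
\end{align*}
This vanishes on $[x_+,\infty)$, because $Y$ does. Write $\mathcal{K}_s(r,b)=\mathcal{K}_s(b,b)+(b-r)\tilde{\mathcal{K}}_s(r,b)$, with $\tilde{\mathcal{K}}_s$ smooth. Then, on $J$,
\begin{align*}
\zeta Y-\Top_s\Psi
=D^{-1/2}\left((1-\tilde\zeta)D^{1/2}(\zeta Y)\right)
-\int_r^\infty\sqrt{b-r}\;\tilde{\mathcal{K}}_s(r,b)\varphi(b)\,\di b .
\end{align*}
As an operator on $Y$, the first term on the right is smoothing and independent of $s$, since $\zeta$ and $1-\tilde\zeta$ have disjoint supports. The second has order $-3/2+1/2=-1$ and depends smoothly on $s$. The left side is supported in $I$.

For $x=x_-$, use the mirror image of this construction. The intervals $A_i\subset I$ then lie to the right of $U$, the roles of $a$ and $b$ in \eqref{eq:LocalWeight} are exchanged, and the fractional integrals are taken over $(-\infty,r)$. The determinant is non-zero because $\ell_+$ is also strictly increasing in $b$.

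Cover $I$ by finitely many of the intervals $U$, and choose the functions $\zeta$ so that their sum is $1$ on $I$. Let $Q_sY$ be the sum of the corresponding weights.
\end{proof}

Fix a non-negative, non-zero $q_*\in C^\infty(\Reals)$ supported in $I$, and let $Y_*=(0,0,q_*)$.

\begin{lemma}[Density]
\label{lem:Density}
The functions $\Top_0\Psi$, with $\Psi$ a weight, together with $Y_*$, span a dense subspace of $H^0_I$.
\end{lemma}

\begin{proof}
Let $h=(h_1,h_2,h_3)\in H^0_I$ be orthogonal to all of them. Let $\varphi$ be a smooth scalar function supported in the interior of $I$, and let $\chi\in C_c^\infty((1,2))$ be non-negative with integral $1$. For small $\tau>0$, take one of $\Psi_\pm$ to be $\tau^{-1}\chi((b-a)/\tau)\varphi(a)$, and the other to be zero. Substituting $a=r-\sigma\tau z$ and $b=r+(1-\sigma)\tau z$ in Lemma \ref{lem:Abel} gives
\begin{align*}
\Top_0\Psi(r)&=\int_1^2\!\!\int_0^1\frac{\chi(z)\,\varphi(a)\,\kappa_\pm(r,a,b;0)}{\sqrt{\sigma(1-\sigma)}}\,\di\sigma\,\di z,\\
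\tau^{-2}r^2Np(r)&=\int_1^2\!\!\int_0^1z^2\chi(z)\,\varphi(a)\,c_\pm(r,a,b;0)\sqrt{\sigma(1-\sigma)}\,\di\sigma\,\di z .
\end{align*}
As $\tau\to0$, these converge in $C^1$ to positive constant multiples of $\varphi(r)\kappa_\pm(r,r,r;0)$ and $\varphi(r)c_\pm(r,r,r;0)$ respectively.

The first limit shows that $h\cdot\kappa_\pm(r,r,r;0)=0$ almost everywhere in $I$. That is,
\begin{align*}
h_1\gamma^2\pm h_2\gamma w+h_3w^2=0,
\end{align*}
where $w>0$ and $\gamma$ belong to the circular orbit of radius $r$. For this orbit, $\partial_rV=0$ reads $rN'\gamma^2=Nw^2$. Therefore
\begin{align*}
h=\xi\,(r^2N',0,-rN),\qquad\text{where }\xi=-h_3/(rN)\in L^2(I).
\end{align*}
By \eqref{eq:Radial}, for every weight,
\begin{align*}
0=\langle h,\Top_0\Psi\rangle=-\int_I\xi\,(r^2Np)'\,\di r .
\end{align*}
The second limit now gives $\int_I\xi\,(c_+\varphi)'\,\di r=0$ for all $\varphi$, with $c_+$ evaluated at $(r,r,r;0)$. As $c_+$ is smooth and positive, $\xi$ is constant. Orthogonality to $Y_*$ forces $\xi=0$.
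\end{proof}

\begin{lemma}[Exact inverse]
\label{lem:Inverse}
For small $s$, there are weights $\Psi^s$, smooth in $(s,a,b)$ and supported in a fixed compact subset of $\Orb$, such that $\Psi^0=0$ and $\mom[F[\Psi^s;s];s\omega]=\mathcal{E}^s$.
\end{lemma}

\begin{proof}
By Rellich's theorem, $S_0$ is compact on $H^0_I$. By Lemma \ref{lem:Density}, there are finitely many $h^{(i)}\in H^0_I$, weights $\Psi^{(i)}$, and numbers $y_i$ such that the operator
\begin{align*}
\tilde S_s=S_s-\sum_i\langle h^{(i)},\cdot\,\rangle\left(\Top_s\Psi^{(i)}+y_iY_*\right)
\end{align*}
has norm less than $1/2$ on $H^0_I$ when $s=0$. The same then holds for small $s$. Like $S_s$, this operator maps $H^m_I$ to $H^{m+1}_I$ and depends smoothly on $s$.

Let $Y^s$ consist of the first three components of $\mathcal{E}^s$, and let $Z^s=(1-\tilde S_s)^{-1}Y^s$. This is a smooth function of $s$ with values in $H^0_I$. From $Z^s=Y^s+\tilde S_sZ^s$ and induction, it is smooth with values in each $H^m_I$. Thus it is smooth in $(s,r)$. Put
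\begin{align*}
\Psi^s&=Q_sZ^s+\sum_i\langle h^{(i)},Z^s\rangle\Psi^{(i)}, &
y(s)&=\sum_iy_i\langle h^{(i)},Z^s\rangle .
\end{align*}
Then $\Psi^0=0$, because $Y^0=0$, and
\begin{align}
\Top_s\Psi^s+y(s)Y_*=(1-\tilde S_s)Z^s=Y^s .
\label{eq:AlmostSolved}
\end{align}

Consider the functional
\begin{align*}
(\rho,j,q)\mapsto\int_I\left(r^2N'\rho+sr^3\omega'j-rNq\right)\di r .
\end{align*}
It annihilates the first three components of any solution of \eqref{eq:Radial}, with $\varpi=s\omega$, that is supported in $I$. By Lemmas \ref{lem:Radial} and \ref{lem:Error}, it annihilates $\Top_s\Psi^s$ and $Y^s$. It does not annihilate $Y_*$, so \eqref{eq:AlmostSolved} gives $y(s)=0$. Thus the first three moments are correct. The fourth is determined from these by \eqref{eq:Radial} and by its vanishing to the left of $I$, so it is correct as well.
\end{proof}

\subsection{Completing the argument}
\label{sec:Closing}

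\begin{lemma}[Rotating shells]
\label{lem:Shell}
Suppose that $J$ carries a static shell and that $\omega\in C^\infty(J)$ has $\supp\omega'\subset I$. For every sufficiently small $\varepsilon\geq0$, there is a smooth $f\geq0$ which, together with the metric \eqref{eq:LT} with $\varpi=\varepsilon\omega$, solves \eqref{eq:EV} over $\Reals\times J\times S^2$. It is invariant under $\partial_t$ and $\partial_\phi$, it vanishes for $r$ near $\partial J$, and the momenta are bounded on its support.
\end{lemma}

\begin{proof}
Let $F_1^s=F[\Psi^s;s]$, with $\Psi^s$ from Lemma \ref{lem:Inverse}, and let $F^s=F_0^s+F_1^s$. Property \eqref{eq:CoreMoments} holds by the definition of $\mathcal{E}^s$. Property \eqref{eq:CoreConfined} follows from Lemma \ref{lem:Error} and \eqref{eq:Range}. By \eqref{eq:Room} and compactness, $F_0^s$ is bounded below on the support of $F_1^s$ by a positive constant independent of small $s$. Since $\Psi^0=0$, $\sup|F_1^s|=O(s)$. So \eqref{eq:CorePositive} holds for small $s$. Now apply Lemmas \ref{lem:StressEnergy} and \ref{lem:Target}.
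\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:Stationary} and \ref{thm:Periodic}]
Take $N$ and $B$ from Lemma \ref{lem:Static}, and let $I_i\subset J_i$ be the inner intervals of the three shells. Let $\omega_1$ and $\omega_3$ be smooth functions of $r$, not identically zero, supported in $I_1$ and $I_3$ respectively. Let $\omega_2$ be smooth, equal to $1$ to the left of $I_2$ and to $0$ to the right of it. For small $\varepsilon>0$, let $R(t)$ be the rotation about $\ez$ through the angle $\varepsilon t$. Define $g$ by \eqref{eq:Metric} with
\begin{align}
\Om(t,r)=\varepsilon\,\omega_1(r)\,\ex+\varepsilon\,\omega_2(r)\,\ez+\tilde\varepsilon\,\omega_3(r)\,R(t)\ex .
\label{eq:Omega}
\end{align}
We take $\tilde\varepsilon=0$ for Theorem \ref{thm:Stationary} and $\tilde\varepsilon=\varepsilon$ for Theorem \ref{thm:Periodic}.

\emph{The equations.} On $J_1$, $\Om=\varepsilon\omega_1\ex$, and on $J_2$, $\Om=\varepsilon\omega_2\ez$. On $J_3$, the change of frame \eqref{eq:RotatingFrame} with $\cv=\varepsilon\ez$ replaces $\Om$ by $\tilde\varepsilon\omega_3\ex$. In each case Lemma \ref{lem:Shell}, with polar coordinates about the appropriate axis, provides $f$ on $J_i$. Extend $f$ by zero. On each component of the complement of the $J_i$, $\Om$ is constant, so $g$ is isometric to $g_0$ and is vacuum. Thus $(g,f)$ is a smooth solution of \eqref{eq:EV} on $\Man$, and property \eqref{it:Flat} holds. Choosing first $\delta$ and then $\varepsilon$ small makes $g$ as close to the Schwarzschild metric as required.

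If $\tilde\varepsilon=0$, then $g$ is independent of $t$. So is $f$: on $J_1$ and $J_2$ this is part of Lemma \ref{lem:Shell}, and on $J_3$ the function \eqref{eq:Ansatz} is then $2F_0(E,L)$ in the rotating frame, which is static and spherically symmetric. If $\tilde\varepsilon=\varepsilon$, then on $J_3$ the solution is stationary in the rotating frame. Since $R$ has period $P=2\pi/\varepsilon$, the map $t\mapsto t+P$ preserves $g$ and $f$.

\emph{The horizon.} Inside $J_3$, $\Om=\varepsilon\ez$. In the coordinates $\tilde t=t/c_\infty$ and $\tilde\phi=\phi-\varepsilon t$, $g$ is the Schwarzschild metric of mass $M$. We attach the remaining regions of the Kruskal spacetime along $r=2M$. This gives a smooth extension with a connected, non-degenerate, bifurcate horizon.

Along causal curves in $\Man$, $B|\di r|\leq N|\di t|$, and $\int (B/N)\,\di r$ diverges at both ends of $(2M,\infty)$. Hence the surfaces of constant $t$ are Cauchy surfaces of $\Man$. Let $W$ be the vector field $\Om\times n$. The integral curves of the null vector fields $N^{-1}(\partial_t+W)\pm B^{-1}\partial_r$ join each point of $\Man$ to the asymptotic region, both to the future and to the past. No point of the attached regions has both properties. This proves \eqref{it:Horizon}.

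Near the horizon, $\partial_t=c_\infty^{-1}\partial_{\tilde t}-\varepsilon\partial_{\tilde\phi}$. This extends smoothly, it is tangent to the horizon, and there
\begin{align*}
g(\partial_t,\partial_t)=4M^2\varepsilon^2\sin^2\theta .
\end{align*}
This proves \eqref{it:Rotating} when $\tilde\varepsilon=0$. The angular velocity of the horizon is $\varepsilon$.

\emph{The Killing fields.} Let $X$ be a Killing field of $(\Man,g)$. Beyond $J_1$, $g$ is a Schwarzschild metric of positive mass, so there
\begin{align}
X=c_0\,\partial_t+\cv\times n
\label{eq:Candidate}
\end{align}
for some $c_0\in\Reals$ and $\cv\in\Reals^3$. Let $\tilde X$ be the vector field defined by the right side of \eqref{eq:Candidate} on all of $\Man$. The metric \eqref{eq:Metric} has no cross terms involving $\di r$, and $B$ depends only on $r$. So the curves of constant $t$ and $n$ are geodesics, with arc length $\int B\,\di r$. The flow of $\tilde X$ permutes these parametrised geodesics, and hence $\tilde X$ is a Jacobi field along each of them. The same is true of $X$, since it is Killing. The two fields agree for large $r$, and therefore $X=\tilde X$ everywhere.

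The inverse metric is
\begin{align*}
g^{-1}=-N^{-2}(\partial_t+W)\otimes(\partial_t+W)+B^{-2}\partial_r\otimes\partial_r+r^{-2}g_{S^2}^{-1}.
\end{align*}
The field $\tilde X$ preserves $N$ and the last two terms. It is therefore Killing exactly when
\begin{align*}
0=[\tilde X,\partial_t+W]=\left(c_0\,\partial_t\Om-\cv\times\Om\right)\times n ,
\end{align*}
that is, when $c_0\partial_t\Om=\cv\times\Om$ for all $t$ and $r$. By \eqref{eq:Omega}, this gives $\cv\times\ex=0$ on $J_1$ and $\cv\times\ez=0$ on $J_2$. Hence $\cv=0$. If $\tilde\varepsilon=0$, this is property \eqref{it:Killing}, and Theorem \ref{thm:Stationary} is proved. If $\tilde\varepsilon=\varepsilon$, then $\partial_t\Om$ does not vanish identically on $J_3$, so $c_0=0$ as well. This proves Theorem \ref{thm:Periodic}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIKLocal} S.~Alexakis, A.~D. Ionescu, and S.~Klainerman, \emph{Hawking's local rigidity theorem without analyticity}, Geom. Funct. Anal. 20 (2010), 845--869.

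\bibitem{AIKKerr} S.~Alexakis, A.~D. Ionescu, and S.~Klainerman, \emph{Uniqueness of smooth stationary black holes in vacuum: small perturbations of the Kerr spaces}, Comm. Math. Phys. 299 (2010), 89--127.

\bibitem{AIKSmall} S.~Alexakis, A.~D. Ionescu, and S.~Klainerman, \emph{Rigidity of stationary black holes with small angular momentum on the horizon}, Duke Math. J. 163 (2014), 2603--2615.

\bibitem{AlexakisSchlue} S.~Alexakis and V.~Schlue, \emph{Non-existence of time-periodic vacuum space-times}, J. Differential Geom. 108 (2018), 1--62.

\bibitem{AmesAndreasson} E.~Ames and H.~Andr\'easson, \emph{Stationary solutions of the axially symmetric Einstein-Vlasov system: present status and open problems}, Class. Quantum Grav. 41 (2024), 073001.

\bibitem{ABS} L.~Andersson, R.~Beig, and B.~G. Schmidt, \emph{Static self-gravitating elastic bodies in Einstein gravity}, Comm. Pure Appl. Math. 61 (2008), 988--1023.

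\bibitem{ABJ} L.~Andersson, P.~Blue, and J.~Joudioux, \emph{Hidden symmetries and decay for the Vlasov equation on the Kerr spacetime}, Comm. Partial Differential Equations 43 (2018), 47--65.

\bibitem{LivingReview} H.~Andr\'easson, \emph{The Einstein-Vlasov system/kinetic theory}, Living Rev. Relativ. 14 (2011), 4.

\bibitem{AKRStatic} H.~Andr\'easson, M.~Kunze, and G.~Rein, \emph{Existence of axially symmetric static solutions of the Einstein-Vlasov system}, Comm. Math. Phys. 308 (2011), 23--47.

\bibitem{AKRRotating} H.~Andr\'easson, M.~Kunze, and G.~Rein, \emph{Rotating, stationary, axially symmetric spacetimes with collisionless matter}, Comm. Math. Phys. 329 (2014), 787--808.

\bibitem{BBSV} J.~Baines, T.~Berry, A.~Simpson, and M.~Visser, \emph{Killing tensor and Carter constant for Painlev\'e-Gullstrand form of Lense-Thirring spacetime}, arXiv:2110.01814.

\bibitem{BrillCohen} D.~R. Brill and J.~M. Cohen, \emph{Rotating masses and their effect on inertial frames}, Phys. Rev. 143 (1966), 1011--1015.

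\bibitem{Chrusciel} P.~T. Chru\'sciel, \emph{On rigidity of analytic black holes}, Comm. Math. Phys. 189 (1997), 1--7.

\bibitem{ChruscielCosta} P.~T. Chru\'sciel and J.~L. Costa, \emph{On uniqueness of stationary vacuum black holes}, Ast\'erisque 321 (2008), 195--265.

\bibitem{DHS} \'O.~J.~C. Dias, G.~T. Horowitz, and J.~E. Santos, \emph{Black holes with only one Killing field}, J. High Energy Phys. 07 (2011), 115.

\bibitem{Eddington} A.~S. Eddington, \emph{The distribution of stars in globular clusters}, Mon. Not. R. Astron. Soc. 76 (1916), 572--585.

\bibitem{Eo} S.~Eo, \emph{Nonlinear phase mixing in Einstein-Vlasov system near Schwarzschild spacetime}, arXiv:2609.13394.

\bibitem{FRW} H.~Friedrich, I.~R\'acz, and R.~M. Wald, \emph{On the rigidity theorem for spacetimes with a stationary event horizon or a compact Cauchy horizon}, Comm. Math. Phys. 204 (1999), 691--707.

\bibitem{Gavrilov} A.~V. Gavrilov, \emph{A steady Euler flow with compact support}, Geom. Funct. Anal. 29 (2019), 190--197.

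\bibitem{GHKMS} F.~Gray, R.~A. Hennigar, D.~Kubiz\v{n}\'ak, R.~B. Mann, and M.~Srivastava, \emph{Generalized Lense-Thirring metrics: higher-curvature corrections and solutions with matter}, arXiv:2112.07649.

\bibitem{GrayKubiznak} F.~Gray and D.~Kubiz\v{n}\'ak, \emph{Slowly rotating black holes with exact Killing tensor symmetries}, arXiv:2110.14671.

\bibitem{Hawking} S.~W. Hawking, \emph{Black holes in general relativity}, Comm. Math. Phys. 25 (1972), 152--166.

\bibitem{HawkingEllis} S.~W. Hawking and G.~F.~R. Ellis, \emph{The large scale structure of space-time}, Cambridge University Press, 1973.

\bibitem{Hormander} L.~H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{HLLZ} Y.~Huang, J.~Li, J.~Li, and X.-P. Zhu, \emph{The uniqueness of smooth stationary black holes}, arXiv:2611.16853.

\bibitem{IKLocal} A.~D. Ionescu and S.~Klainerman, \emph{On the local extension of Killing vector-fields in Ricci flat manifolds}, J. Amer. Math. Soc. 26 (2013), 563--593.

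\bibitem{IKReview} A.~D. Ionescu and S.~Klainerman, \emph{Rigidity results in general relativity: a review}, arXiv:1501.01587.

\bibitem{JabiriStatic} F.~E. Jabiri, \emph{Static spherically symmetric Einstein-Vlasov bifurcations of the Schwarzschild spacetime}, Ann. Henri Poincar\'e 22 (2021).

\bibitem{JabiriKerr} F.~E. Jabiri, \emph{Stationary axisymmetric Einstein-Vlasov bifurcations of the Kerr spacetime}, arXiv:2202.10245.

\bibitem{Radu1} A.~F. Radu, \emph{On rigidity of stationary black holes under a nontrapping assumption}, arXiv:2609.23872.

\bibitem{Radu2} A.~F. Radu, \emph{Rigidity of stationary black holes with small ADM angular momentum}, arXiv:2610.09729.

\bibitem{Rein} G.~Rein, \emph{Static solutions of the spherically symmetric Vlasov-Einstein system}, Math. Proc. Cambridge Philos. Soc. 115 (1994), 559--570.

\bibitem{RidgwayWeinberg} S.~A. Ridgway and E.~J. Weinberg, \emph{Static black hole solutions without rotational symmetry}, Phys. Rev. D 52 (1995), 3440--3456.

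\bibitem{Schwarzschild} M.~Schwarzschild, \emph{A numerical model for a triaxial stellar system in dynamical equilibrium}, Astrophys. J. 232 (1979), 236--247.

\bibitem{Will} C.~M. Will, \emph{Perturbation of a slowly rotating black hole by a stationary axisymmetric ring of matter. I. Equilibrium configurations}, Astrophys. J. 191 (1974), 521--531.

\end{thebibliography}

\end{document}
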